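\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\HH{{\mathcal H}}
\def\CC{{\mathcal C}}
\def\OO{{\mathcal O}}
\def\Ebar{\overline{\mathcal E}}
\def\Mt{\widetilde M}
\def\kk{{\mathbf k}}
\def\mm{{\mathfrak m}}
\def\dbar{\overline\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[An $L^2$-Index Theorem on Monopole Moduli Spaces]
{An $L^2$-Index Theorem for Dirac Operators on Monopole Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^2$-kernel is determined for Dirac operators coupled to tautological
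bundles over the moduli space of centred $SU_2$ monopoles of arbitrary charge
$k$, under a non-integrality condition which makes them Fredholm. The kernel
is a coherent cohomology group of a family of Hessenberg varieties, and its
character is an explicit sum over the ordered partitions of $k$. As an
application, the dyon spectrum predicted by Seiberg and Witten, and in
particular by S-duality of the theory with four flavours, is established for
all coprime magnetic and electric charges. Another case of the formula gives
the Betti numbers of the moduli space of stable bundles of rank $k$ on a curve.
\end{abstract}

\maketitle

\section{Introduction}

On a complete non-compact spin manifold, the index problem for a coupled
Dirac operator has two parts: to decide when the operator is Fredholm in
$L^2$, and to find what infinity contributes to the index. Nye and Singer
\cite{NS} solved both on $S^1\times\R^3$, where the answers depend on the
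holonomy round the circle at infinity. The extension to manifolds with fibred
boundary, which they anticipated, can be found in \cite{LMP}.

The manifold $S^1\times\R^3$ is the moduli space of $SU_2$ monopoles of charge
one. In charge two, removing the centre leaves the Atiyah--Hitchin manifold,
whose end is again fibred by circles. In charge $k\geq3$ a monopole can break
into clusters on many different scales, and the theorems for fibred
boundaries no longer apply.

It is on these spaces that physics makes its sharpest predictions about
$L^2$-kernels. One is Sen's conjecture on harmonic forms \cite{Sen}; see
\cite{SS,Hit00}, the proof for $k=3$ in \cite{KR}, and the coprime case
announced in \cite{FKS}. Another comes from the work of Seiberg and Witten
\cite{SW} on gauge theory with $N\leq4$ flavours of quark. It concerns the
Dirac operator coupled to exterior powers of the bundle of zero modes of the
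Callias operator \cite{Cal,MS}. For $N=4$, S-duality requires exactly eight
harmonic spinors for each coprime pair of magnetic and electric charges. This
was formulated, and checked for $k=2$ by index theory on the Atiyah--Hitchin
manifold, by Sethi, Stern and Zaslow \cite{SSZ} and by Gauntlett and Harvey
\cite{GH}. We know of no earlier proof for any $k\geq3$. Related conjectures
are collected in \cite{MRV}.

In this paper we prove an index theorem which holds for every $k$, show that
it computes the kernel itself, and deduce this prediction.

\subsection{Statement of results}\label{sec:results}

Fix $k\geq2$. Let $\Mt$ be the moduli space of strongly centred monopoles of
charge $k$, and let $M=\Mt/\Z_k$ be the centred moduli space \cite{AH}. It is
a complete hyperk\"ahler manifold of dimension $4(k-1)$, on which $SU_2$ acts
by rotations. It carries the following equivariant bundles with unitary
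connection, whose precise definitions are in \S\ref{sec:nahm}:
\begin{itemize}
\item the $Sp_{k-1}$-bundle $E$, of rank $2k-2$, with
$TM\otimes\C=E\otimes\C^2$;
\item for $0<s<1$, the $SU_k$-bundle $V_s$ of zero modes of the Callias
operator with mass $s-\frac12$;
\item for $d\in\Z$, a flat line bundle $L_d$ associated with $\Mt\to M$.
\end{itemize}
We use the spin structure given by the hyperk\"ahler structure. For $0<m<k$
put $\varpi_m=\diag(1,\dots,1,0,\dots,0)-m/k$, with $m$ entries equal to $1$.

\begin{definition}
A \emph{tautological bundle} is one of the form
\[
\E=R_0(E)\otimes R_1(V_{s_1})\otimes\dots\otimes R_N(V_{s_N})\otimes L_d,
\]
where $R_0$ is a representation of $Sp_{k-1}$ and $R_1,\dots,R_N$ are
representations of $SU_k$. If $\lambda=(\lambda_1,\dots,\lambda_N)$, where
$\lambda_i$ is a weight of $R_i$, put
\[
b_m(\lambda)=\sum_i s_i\langle\lambda_i,\varpi_m\rangle-\frac{dm}{k}.
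\]
We call $\E$ \emph{admissible} if no $b_m(\lambda)$, $0<m<k$, is an integer.
\end{definition}

Let $D$ be the Dirac operator coupled to $\E$, and $\HH(\E)$ its
$L^2$-kernel. The numbers $\exp 2\pi i b_m(\lambda)$ will turn out to be the
limiting holonomies round the relative phase of two distant clusters of
charges $m$ and $k-m$.

\begin{theorem}\label{thm:fredholm}
If $\E$ is admissible then $D$ is Fredholm from the Sobolev space $W^1$ to
$L^2$.
\end{theorem}

To state the index formula, let $\kk=(k_1,\dots,k_l)$ be an ordered partition
of $k$, with partial sums $m_a=k_1+\dots+k_a$ and $m_0=0$. Put
\[
Z_\kk(t)=\frac{t^{k_1^2+\dots+k_l^2-1}}
{(1-t^2)^{l-1}\prod_{a=1}^l\prod_{j=2}^{k_a}(1-t^{2j})(1-t^{2j-2})}.
\]
Let $e_\kk(t)\in Sp_{k-1}$ have eigenvalues $t^{\pm1}$, repeated $l-1$ times,
and $t^{\pm(2j-1)}$ for $1\leq a\leq l$, $2\leq j\leq k_a$. Let
$\Theta_\kk(s)$ be the diagonal $k\times k$ matrix whose entry in position
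$m_{a-1}+j$, $1\leq j\leq k_a$, is
\[
2j-1-k_a+(1-2s)(k-m_{a-1}-m_a).
\]
Write $\{b\}$ for the fractional part of $b$.

\begin{theorem}\label{thm:index}
Let $\E$ be admissible. When spinors are identified with $(0,*)$-forms,
$\HH(\E)$ lies in degree $k-1$, so the $L^2$-index is
$(-1)^{k-1}\dim\HH(\E)$. The trace of $\diag(t,t^{-1})\in SU_2$ on $\HH(\E)$ is
\begin{equation}\label{eq:index}
\sum_{\kk}(-1)^{l-1}Z_\kk(t)\,\tr R_0(e_\kk(t))
\sum_\lambda t^{\sum_i\langle\lambda_i,\Theta_\kk(s_i)\rangle}
\prod_{a=1}^{l-1}
\frac{t^{2(k_a+k_{a+1})\{b_{m_a}(\lambda)\}}}{1-t^{2(k_a+k_{a+1})}},
\end{equation}
where the weights $\lambda$ are counted with multiplicity.
\end{theorem}

The term $l=1$ comes from the axially symmetric monopole. The remaining terms
are the contribution of infinity.

\begin{corollary}\label{cor:betti}
Let $d$ be prime to $k$, and let $\mathcal N$ be the moduli space of stable
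bundles of rank $k$ and fixed determinant of degree $d$ on a curve of genus
$g\geq2$. Then
\[
\HH\big((\Lambda^*E)^{\otimes g}\otimes L_d\big)\cong H^*(\mathcal N,\C)
\]
as representations of $SU_2$, with the Lefschetz action on the right. For
$g=1$ the left side is one-dimensional.
\end{corollary}

The case $g=1$ is the coprime case of Sen's conjecture. A relation with
bundles on curves is suggested by the geometric engineering of gauge theories
(compare \cite{CDMMS}). The corollary is proved in Appendix~\ref{sec:betti}.

\subsection{A sketch of the proof}

We work with Nahm's equations, and need no asymptotic expansion of the metric.
Near infinity there are locally defined circle actions, of the kind used by
Segal and Selby \cite{SS}. We show that their generators have almost constant
length, so that by Bochner's formula they are almost parallel. The first proof
of the Fredholm criterion in \cite{NS} can then be adapted to give
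Theorem~\ref{thm:fredholm}.

As a complex manifold, $M$ is fibred over $\C^{k-1}$ by abelian groups. The
fibres can be compactified to Hessenberg varieties, giving a manifold $X$
studied by B\u alibanu \cite{Bal}. In \S\ref{sec:asym} we show that near the
boundary divisor our metrics agree with algebraic models, up to powers of a
logarithm. The estimates use ideas of Donaldson \cite{Don} and Simpson
\cite{Sim}. Because $D$ is Fredholm, such errors do not affect cohomology. A
resolution by $L^2$ forms, in the manner of Zucker \cite{Zuc}, and Nakayama's
lemma then identify $\HH(\E)$ with the cohomology of a vector bundle on $X$.
Formula \eqref{eq:index} is the Lefschetz formula for this bundle.

\subsection{Application: counting dyons}\label{sec:dyons}

In the theory with $N$ massless flavours, the bound states of magnetic charge
$k$ are the $L^2$ harmonic spinors on $\Mt$ with values in
$\Lambda^*(V_{1/2}\otimes\C^N)$ \cite{SSZ,GH}. Since $V_{1/2}$ is real, the
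flavour group $Spin_{2N}$ acts on this bundle. The electric charge $n$ enters
through a character of $\Z_{2k}$. As we recall in \S\ref{sec:dyonproof}, the
states of charge $(k,n)$ form the space $\HH(\F_n)$, where
\[
\F_n=\bigoplus_{\ell\equiv n\ (\mathrm{mod}\ 2)}
\Lambda^\ell(V_{1/2}\otimes\C^N)\otimes L_{(n-\ell)/2}.
\]

\begin{theorem}\label{thm:dyons}
{\rm(i)} Let $N=4$ and let $n$ be prime to $k$. Then $\HH(\F_n)$ has dimension
$8$ and rotations act trivially on it. If $k$ is even it is the vector
representation of $Spin_8$. If $k$ is odd it is one or the other half-spin
representation, according to the parity of $n$.

{\rm(ii)} Let $N\leq3$ and let $n$ be prime to $k$. Then $\HH(\F_n)=0$, unless
$N=3$ and $k=2$, when it has dimension $1$.

{\rm(iii)} Let $k$ be even and $d$ prime to $k/2$. If the four masses
$s_i-\frac12$ are sufficiently small and linearly independent over
$\mathbb Q$, then $\HH(\bigotimes_{i=1}^4\Lambda^{k/2}V_{s_i}\otimes L_d)$ is
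the irreducible two-dimensional representation of $SU_2$.
\end{theorem}

Parts (i) and (ii) are the predictions of \cite{SW} for coprime charges. Part
(iii) gives the S-duals of the vector boson, after a small mass deformation.
When the masses vanish and $(k,n)$ are not coprime, the bundle is in general
not admissible. We do not treat those sectors.

\section{On the complex geometry of the moduli space}

\subsection{Nahm data}\label{sec:nahm}

By \cite{Hit83,Nak}, $\Mt$ is isometric, up to scale, to the space of
$\mathfrak{su}_k$-valued solutions $(T_0,\dots,T_3)$ of Nahm's equations on
$(0,1)$ with the poles described below, modulo gauge transformations equal to
$1$ at both ends. The metric is the $L^2$ norm of \emph{horizontal}
variations, that is, those orthogonal to the gauge orbit. These are bounded on
$(0,1)$.

Choose an axis and put $\alpha=T_0+iT_1$, $\beta=T_2+iT_3$. In a gauge with
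$T_0=0$ the equations read
\[
\beta'+[\alpha,\beta]=0,\qquad \mu:=\alpha'+\tfrac12[\beta,\beta^*]=0.
\]
Up to smooth terms, $(\alpha,\beta)$ equals $(H,J)/s$ near $0$ and
$(-H,J)/(1-s)$ near $1$. Here $[H,J]=J$ and $[J,J^*]=2H$ define the
irreducible representation on $\C^k$. Let $e$ be a unit vector of lowest
weight.

There is a unique solution $v_0$ of $v'+\alpha v=0$ with
$s^{-(k-1)/2}v_0\to e$ at $0$, and likewise a solution $v_1$ at the other end.
Both are cyclic for $\beta$. Let
\[
q(z)=\det(z-\beta)=z^k+q_2z^{k-2}+\dots+q_k.
\]
The \emph{left frame} $v_0,\beta v_0,\dots,\beta^{k-1}v_0$ identifies the
solutions with $\C[z]/q$, with basis $1,z,\dots,z^{k-1}$. In this frame
$\alpha=0$, $\beta$ is the companion matrix $\beta_q$, and the Hermitian metric
becomes a path $h_s$ of metrics. The \emph{right frame} $(\beta^jv_1)$ is
obtained by multiplying by a unit $p\in\C[z]/q$, which we also regard as a
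matrix. Donaldson's theorem \cite{Don} gives an isomorphism of complex manifolds
\[
\Mt\cong\{(q,p):p\in SL_k(\C),\ p\beta_q=\beta_qp\}.
\]

The bundle $V_s$ is associated with evaluation of gauge transformations at $s$,
and its connection is given by horizontal lifts. Under the Nahm transform it is
the bundle of zero modes, with the connection given by $L^2$ projection. (The
derivative of the transform, computed with that connection, is
quaternion-linear \cite{Nak}, and so is horizontal.) Its curvature has type
$(1,1)$ for every complex structure, so it is Yang--Mills.

A $k$th root of unity $\zeta$ acts on $\Mt$ by $p\mapsto\zeta p$, through a
gauge transformation which is $1$ at $0$ and central at $1$. This fixes the
left frame, and we use it to push $V_s$ down to $M$. Sections of $L_d$ are
functions with $\phi(q,\zeta p)=\zeta^{-d}\phi(q,p)$.

Rotations act on $(T_1,T_2,T_3)$, followed by a gauge transformation which
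restores the residues. Put $x=t^{-2}$. The rotation $\diag(t,t^{-1})$ about the
axis multiplies the roots of $q$ by $x$ and takes $p(z)$ to $p(z/x)$. On $V_s$
the frame element $z^j$ has weight $t^{2j-k+1}$. Equivariantly,
\begin{equation}\label{eq:equiv}
E=t\cdot T^{1,0}M,\qquad S=t^{k-1}\cdot\Lambda^{0,*},\qquad
D=\sqrt2(\dbar+\dbar^*),
\end{equation}
where $S$ is the spin bundle.

\subsection{Tangent vectors}\label{sec:tangent}

We work in the left frame and take norms with $h_s$. Let $(\dot q,\dot p)$ be a
tangent vector. A \emph{representative} of it is a bounded pair
\[
(a,b)=(-\xi',\ \dot\beta_q+[\xi,\beta_q]),
\]
where $\xi(s)$ is a matrix with $|\xi|=O(s)$ at $0$ and
$|\xi+\dot pp^{-1}|=O(1-s)$ at $1$. The definition is symmetric between the two
frames, since
\begin{equation}\label{eq:tangent}
\dot\beta_q-[\dot pp^{-1},\beta_q]=p\dot\beta_qp^{-1}.
\end{equation}
The horizontal variation is a representative. The corresponding $\xi=\xi_0$ is
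the variation of the left frame, so $\xi_0(s)$ is the connection form of $V_s$
evaluated on $(\dot q,\dot p)$.

\begin{lemma}\label{lem:var}
Every representative satisfies
\[
\int_0^1(|a|^2+|b|^2)\,ds\geq\|(\dot q,\dot p)\|^2+\sup_s|\xi-\xi_0|^2.
\]
\end{lemma}

\begin{proof}
Let $\eta=\xi-\xi_0$, which vanishes to first order at both ends. By the
linearized real equation and the gauge condition, the horizontal variation is
orthogonal to the complex gauge variation generated by $\eta$. In a unitary
gauge with $T_0=0$, integration by parts and $\mu=0$ show that the squared norm
of the latter is
\[
Q(\eta)=\int|\eta'|^2+|[\alpha,\eta]|^2+\tfrac12|[\beta,\eta]|^2
+\tfrac12|[\beta^*,\eta]|^2\geq\sup|\eta|^2.\qedhere
\]
\end{proof}

Thus $\xi_0$ is the unique minimizer, and is complex-linear in
$(\dot q,\dot p)$. So the left frame is a holomorphic frame of $V_s$.

The parallel holomorphic symplectic form is
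$\omega=\int\tr(a_1b_2-a_2b_1)\,ds$. Integration by parts shows that it can be
evaluated on any representatives. For a vector $(0,f(\beta_q)p)$ tangent to a
fibre of $q$, take $\xi$ to be a scalar function times $f(\beta_q)$. Its pairing
with $(\dot q,\dot p)$ is then $\tr(f(\beta_q)\dot\beta_q)$. Hence the volume form
$\omega^{k-1}$ is invariant under translation along the fibres, which are
abelian groups.

The curvatures of $M$ and $V_s$ are bounded. Indeed, the inequality for $Q$
shows that its Green's operator $G$ has norm at most $1$ from $L^1$ to
$L^\infty$. The curvature of $V_s$ is the value at $s$ of $G$ applied to a
bracket of two horizontal vectors. By the formulae of Gauss and O'Neill, the
curvature of $M$ is a sum of pairings of such expressions with another bracket.
Since $M$ is Ricci-flat and $V_s$ is Yang--Mills, all derivatives of curvature
are bounded too. Interior elliptic estimates therefore hold uniformly, after
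pulling back by the exponential map to balls of a fixed radius.

\subsection{Compactifying the fibres}\label{sec:X}

Following \cite{Bal}, let $X$ be the variety of pairs $(q,F)$, where
$F_1\subset\dots\subset F_k$ is a complete flag in $\C[z]/q$ with
$zF_i\subset F_{i+1}$. Let $\pi:X\to\C^{k-1}$ be the proper map
$(q,F)\mapsto q$. Choose locally a holomorphic frame $U=(u_1,\dots,u_k)$ of
determinant $1$ adapted to the flag, and write
\[
zu_m\equiv w_mu_{m+1}\pmod{F_m}.
\]
Companion matrices are transverse to conjugacy classes, so
$(q,U)\mapsto U^{-1}\beta_qU$ is a submersion to $\mathfrak{sl}_k$. It follows
that $X$ is smooth and that $\Sigma=\bigcup_m\{w_m=0\}$ is a divisor with
normal crossings. It also follows that $q$ has distinct roots on a dense subset
of $\Sigma$.

Off $\Sigma$ the vector $u_1$ is a unit and determines the flag, so
$X\setminus\Sigma=M$. More generally, the $z$-invariant members of a flag define
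a factorization of $q$ into $l$ monic factors. The flags giving one
factorization form a product of $l$ groups of units modulo scalars, of total
dimension $k-l$. Hence every fibre of $\pi$ has dimension $k-1$, and $\pi$ is
flat. The generic fibre is a smooth toric variety.

Let $\varphi_j$ be the characteristic polynomial of the leading $j\times j$
block of $U^{-1}\beta_qU$. Then $\varphi_j(z)u_1=w_1\cdots w_ju_{j+1}$. Since
$p$ is proportional to $u_1$ and $\det p=1$, this gives
\begin{equation}\label{eq:cartan}
p\,\varphi_{i-1}=\tau_iu_i,\qquad \tau_i=\prod_m w_m^{-(\varpi_m)_{ii}}.
\end{equation}
The choice of branch is the choice of a point of $\Mt$. Note that both $(u_i)$
and $(\varphi_{i-1})$ remain frames along $\Sigma$.

\section{The algebraic boundary versus asymptotics}\label{sec:asym}

Put $\sigma=\min(s,1-s)$. For $y\in M$ define
\[
r(y)=\Big(4^{2\cdot k!}+\sum_{j=2}^k\int_{SU_2}|q_j(uy)|^{2\cdot k!/j}\,du
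\Big)^{1/(2\cdot k!)}.
\]
The functions $u\mapsto q_j(uy)$ lie in a fixed finite-dimensional space. So $r$
is comparable to $1$ plus the largest spectral radius of $\beta$ over all
choices of axis.

For two metrics put $\dist(h,\tilde h)=\max_v|\log(|v|_h/|v|_{\tilde h})|$. We
use Donaldson's convexity lemma \cite[\S2]{Don}: given a solution of the complex
equation and any two paths of metrics,
\begin{equation}\label{eq:don}
\dist(h_s,\tilde h_s)''\geq-C(|\mu(h)|+|\mu(\tilde h)|)
\end{equation}
in the weak sense. Also, if $v'+\alpha v=0$ in any tensor representation and
$\mu=0$, then differentiating twice and using Cauchy--Schwarz gives
\begin{equation}\label{eq:convex}
(\log|v|)''\geq\frac{|\beta^*v|^2-|\beta v|^2}{2|v|^2}.
\end{equation}

There are two comparison metrics. In the first, $h^0_s$, the $z^j$ are
orthogonal with norms $s^{(k-1)/2-j}|J^je|$. The second, $\gamma_s$, is the
geodesic from the metric making the left frame orthonormal to the one making
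the right frame orthonormal. Put $\varrho=\dist(\gamma_0,\gamma_1)$. By
interpolation, a bounded change in $\gamma_0$ and $\gamma_1$ makes a bounded
change in $\gamma_s$, and an endomorphism bounded for $\gamma_0$ and $\gamma_1$
is bounded for $\gamma_s$.

\begin{lemma}\label{lem:est}
{\rm(i)} If the roots of $q$ have modulus at most $R$, then
$|\beta|\leq C(R+1/\sigma)$. Consequently $|T_i|\leq C(r+1/\sigma)$ for
$i=1,2,3$, $|dq_j|\leq Cr^{j-1}$ and $|dr|\leq C$.

{\rm(ii)} For $s\leq1/r$ we have $\dist(h_s,h_s^0)\leq C$. The same holds at the
other end, in the right frame.

{\rm(iii)} $\varrho\leq Cr$, and so $r$ is proper.

{\rm(iv)} If $q$ stays in a bounded set, then $\dist(h_s,\gamma_s)\leq C\log r$
for $\sigma\geq1/r$, and $r\leq C(1+\varrho)$.
\end{lemma}

\begin{proof}
(i) A normal nilpotent matrix is zero. So by compactness
$|[\beta,\beta^*]|\geq c|\beta|^2$ wherever $|\beta|\geq CR$, and there
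\eqref{eq:convex} gives $(\log|\beta|)''\geq c|\beta|^2$. On the interval
$(s_0,s_1)$ of length $\sigma$ centred at the given point, let
$u=A/(s-s_0)+A/(s_1-s)$. Then $(\log u)''\leq u^2/A^2$. If $A$ is large, at a
maximum of $|\beta|/u$ we must have $|\beta|\leq\max(u,CR)$. As $u$ is least at
the centre, the bound follows. Varying the axis bounds the $T_i$. Finally
$|\dot q_j|\leq C|\beta(s)|^{j-1}|b(s)|$ for each $s$; average this over
$[\frac14,\frac34]$.

(ii) The path $h^0$ solves the real equation when $q=z^k$. For general $q$ and
$s\leq1/r$, in an $h^0$-orthonormal frame
$\beta_q=J/s+O(\sum_j|q_j|s^{j-1})=J/s+O(r^2s)$. So $|\mu(h^0)|\leq Cr^2$. The
function $\delta=\dist(h,h^0)$ tends to $0$ at $0$. It satisfies
$\delta''\geq-Cr^2$ by \eqref{eq:don}, and $|\delta'|\leq Cr$ near $s=1/r$ by
(i). Hence $\delta'\leq Cr$ on $(0,1/r)$.

(iii) By (ii), $\dist(h_{1/r},\gamma_0)$ and $\dist(h_{1-1/r},\gamma_1)$ are at
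most $C\log r$. By (i), the path $h_s$ has length at most $Cr$ between these
points.

(iv) Now let $\delta=\dist(h,\gamma)$. By (iii) and its proof,
$\delta\leq C\log r$ where $\sigma=1/r$. Apply \eqref{eq:don} with $\beta$
replaced by $0$. Then $\gamma$ has no error, and the error of $h$ is
$\frac12|[\beta,\beta^*]|\leq C/\sigma^2$. So $\delta-C\log(s(1-s))$ is convex,
which proves the first claim.

For the second, work with $T_0=0$, so that $r\leq C(1+|\alpha(\frac12)|)$. Since
$\alpha$ is trace-free, some solution $v$ has
$(\log|v|)'\geq c|\alpha(\frac12)|$ at $s=\frac12$. By \eqref{eq:convex},
\[
c|\alpha(\tfrac12)|-C\leq\dist(h_{1/2},h_{3/4})\leq\varrho+C\log r.\qedhere
\]
\end{proof}

One construction of representatives will be used twice. Suppose
$\dot p=A_0p+pA_1$. Let $\xi$ be continuous and piecewise linear, with
\begin{equation}\label{eq:test}
\xi=\begin{cases}0&s\leq1/(2r),\\ -A_0&\sigma\geq1/r,\\
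-\dot pp^{-1}&s\geq1-1/(2r).\end{cases}
\end{equation}
Where $\sigma\geq1/r$ we then have $a=0$ and, by \eqref{eq:tangent},
\begin{equation}\label{eq:middle}
b=\dot\beta_q-[A_0,\beta_q]=p(\dot\beta_q+[A_1,\beta_q])p^{-1}.
\end{equation}
On $s\leq1/r$ the pair $(a,b)$ involves only $\dot q$ and $A_0$. On
$s\geq1-1/r$, in the right frame, it involves only $\dot q$ and $A_1$.

Call two metrics \emph{polynomially equivalent} if each is at most $Cr^C$ times
the other.

\begin{proposition}\label{prop:compare}
Near any point of $\Sigma$:

{\rm(i)} $r$ is comparable to $1+\sum_m|\log|w_m||$;

{\rm(ii)} the metric of $V_s$ is polynomially equivalent to the one in which the
$\tau_i^su_i$ are orthonormal;

{\rm(iii)} the metric of $M$ is polynomially equivalent to a smooth metric on
$TX(-\log\Sigma)$, and $\omega$ extends to a symplectic form on this bundle.
\end{proposition}

\begin{proof}
By \eqref{eq:cartan}, up to bounded error the $u_i$ are orthonormal for
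$\gamma_0$ and the $\tau_iu_i$ are orthonormal for $\gamma_1$. So (i) and (ii)
follow from Lemma~\ref{lem:est}.

Differentiate \eqref{eq:cartan} along a bounded logarithmic vector field. Each
$\dot\tau_i/\tau_i$ is bounded, so $\dot p=A_0p+pA_1$ with $\dot q,A_0,A_1$
bounded. Use the representative \eqref{eq:test}. On $\sigma\leq1/r$ it is
$O(r^C)$ by Lemma~\ref{lem:est}(ii), because $|\dot\beta_q|_{h^0}=O(s)$. On
$\sigma\geq1/r$, \eqref{eq:middle} shows that $b$ is bounded for $\gamma_0$ and
$\gamma_1$. It is therefore bounded for $\gamma_s$, and $O(r^C)$ for $h_s$.
Lemma~\ref{lem:var} now gives the upper bound in (iii).

The coefficients of $\omega$ in a logarithmic frame are thus holomorphic and
$O(r^C)$, so they extend over $\Sigma$. An invariant volume form on a torus has a
simple pole along each boundary divisor of a smooth toric compactification. By
\S\ref{sec:tangent} and \S\ref{sec:X}, $\omega^{k-1}$ is therefore non-zero, as a
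logarithmic form, at the generic points of $\Sigma$. Its zero set is a divisor
contained in $\Sigma$, so is empty. The determinant of the metric in a
logarithmic frame is thus bounded below. With the upper bound, this gives the
lower bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:fredholm}}

By Anghel's criterion \cite{Ang}, it is enough to show that
$\|D\psi\|\geq c\|\psi\|$ for compactly supported $\psi$ vanishing on a fixed
compact set. Since $M$ is Ricci-flat it has the volume doubling property. So for
each $L$ there are functions $\chi_j$, supported in balls of radius $L$, with
$\sum\chi_j^2=1$ and $\sum|d\chi_j|^2\leq C/L^2$. Then
\[
\sum_j\|D(\chi_j\psi)\|^2\leq\|D\psi\|^2+CL^{-2}\|\psi\|^2.
\]
It therefore suffices to prove the estimate, with $c$ independent of $L$, for
$\psi$ supported in a ball of radius $L$ on which $r$ is sufficiently large.
Below, $o(1)$ refers to $r\to\infty$ with $L$ fixed.

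\subsection{An almost parallel vector field}

After a rotation, the roots of $q$ at the centre of the ball have diameter at
least $cr$. They can then be divided into two sets, of sizes $m$ and $k-m$, at
distance at least $cr$ (with a smaller $c$). By Lemma~\ref{lem:est}(i) this
division persists on any concentric ball of fixed radius.

Let $P$ be the spectral projection of $\beta$ for the first set, and put
\[
\Pi=P-m/k,\qquad \kappa=\tr\Pi^2=m(k-m)/k.
\]
Let $Y$ be the holomorphic vector field $(\dot q,\dot p)=(0,\Pi p)$.

\begin{lemma}\label{lem:Y}
We have $\|Y\|^2=\kappa+O(1/r)$. For fixed $s$, the connection form of $V_s$ on
$Y$ is $\xi_0(s)=-s\Pi+O(r^{-1/2})$.
\end{lemma}

\begin{proof}
First we show that $P$ is almost orthogonal, as in \cite{Moc}. It is a polynomial
in $\beta/r$ with bounded coefficients. So on $\sigma\geq1/r$ it is bounded, and
$|[P,P^*]|\leq C|[\beta,P^*]|/r$. For any projection of rank $m$ one has
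$|[P,P^*]|^2\geq|P|^2-m$. Hence, by \eqref{eq:convex}, the non-negative function
$u=|P|^2-m=|\Pi|^2-\kappa$ satisfies
\[
u''\geq|[\beta^*,P]|^2\geq cr^2u.
\]
Therefore $u\leq Ce^{-cr\sigma}$ on $\sigma\geq1/r$.

Represent $Y$ using $\xi=-\chi\Pi$, where $\chi$ rises linearly from $0$ at $1/r$
to $1$ at $1-1/r$, and is constant outside this interval. Then
$(a,b)=(\chi'\Pi,0)$, which has squared norm $\kappa+O(1/r)$.

For a lower bound we use the vector $Y'$ which moves the two clusters apart. In
the basis $(z/r)^j$, the matrix $\beta_q/r$ is a bounded companion matrix and
$\Pi$ is bounded. By transversality we can solve
\[
\Pi=\dot\beta_q-[A,\beta_q]
\]
with $\dot\beta_q$ and $rA$ bounded in this basis. The pair
$Y'=(\dot q,Ap-pA)$ satisfies \eqref{eq:tangent}, so is a tangent vector.
Represent it by \eqref{eq:test}, with $A_0=A$ and $A_1=-A$. The representative is
$(0,\Pi)$ on $\sigma\geq1/r$, and is bounded elsewhere by
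Lemma~\ref{lem:est}(ii). So $\|Y'\|^2\leq\kappa+O(1/r)$.

Our two representatives give $\omega(Y,Y')=\kappa$, and
$|\omega(Y,Y')|\leq\|Y\|\|Y'\|$. Hence $\|Y\|^2\geq\kappa-O(1/r)$. Both claims now
follow from Lemma~\ref{lem:var}.
\end{proof}

As $Y$ is holomorphic and bounded, all its derivatives are bounded. By
interpolation the derivatives of $|Y|^2$ are $o(1)$. Bochner's formula
$\Delta|Y|^2=2|\nabla Y|^2$ gives $\nabla Y=o(1)$, and then $\nabla^2Y=o(1)$ by
interpolation again.

Up to sign, the contraction of $Y$ with the curvature of $T^{1,0}M$ is
$\dbar\nabla Y$, which is $o(1)$. Its contraction with the curvature of $V_s$ is
$\dbar\theta$, where $\theta=\xi_0(s)+s\Pi=o(1)$; here we use that $\Pi$ is
holomorphic. This shows that all derivatives of $\dbar\theta$, and hence of
$\theta$, are bounded. By interpolation $\dbar\theta=o(1)$.

Let $K$ be the real vector field generating $p\mapsto e^{i\vartheta\Pi}p$, and
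let $F$ be the curvature of $S\otimes\E$. We have proved
\begin{equation}\label{eq:K}
|K|\leq C,\qquad\nabla K=o(1),\qquad\iota_KF=o(1).
\end{equation}

\subsection{The estimate}

Write $\operatorname{cl}$ for Clifford multiplication. By \eqref{eq:K},
\[
D\operatorname{cl}(K)+\operatorname{cl}(K)D=-2\nabla_K+o(1),\qquad
\|[D,\nabla_K]\psi\|=o(1)\|\psi\|_{W^1}.
\]
Apply the first identity to $\psi$, pair with $\nabla_K\psi$, and integrate by
parts using the second. Since $\|\psi\|_{W^1}\leq C(\|D\psi\|+\|\psi\|)$, we obtain
\begin{equation}\label{eq:upper}
\|\nabla_K\psi\|\leq C\|D\psi\|+o(1)\|\psi\|.
\end{equation}

The flow of $K$ preserves volume. It has period $2\pi$ on $M$, because
$e^{2\pi i\Pi}=e^{-2\pi im/k}$ is scalar. Its orbits have bounded length, so they
stay in the region where our estimates hold. The holonomy round an orbit is
$1+o(1)$ on $TM$, because $\nabla K=o(1)$; the same is then true on $E$ and $S$.
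On $V_s$ it is $e^{2\pi is\Pi}+o(1)$, by Lemma~\ref{lem:Y} and because $\Pi$ is
constant along the orbit in the left frame. On $L_d$ it is $e^{-2\pi idm/k}$.

The holonomy of $S\otimes\E$ thus has eigenvalues $e^{2\pi ib_m(\lambda)}+o(1)$.
By admissibility these are bounded away from $1$. Fourier series on each orbit
give $\|\nabla_K\psi\|\geq c\|\psi\|$, with $c$ depending only on $\E$. Together
with \eqref{eq:upper}, this proves Theorem~\ref{thm:fredholm}.

\section{Proof of the index theorem}

\subsection{Forms of polynomial growth}

Let $\CC$ be the complex of $\E$-valued $(0,*)$-forms $\psi$ on $M$ such that
$\psi$ and $\dbar\psi$ lie in $r^aL^2$ for some $a$.

\begin{lemma}\label{lem:hodge}
The inclusion $\HH(\E)\to\CC$ induces an isomorphism $\HH(\E)\cong H^*(\CC)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:fredholm}, a small circle about $0$ misses the spectrum of
$D$ and encloses no point of it other than $0$. Since $dr$ is bounded,
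conjugation by $(r+L)^a$ changes $D$ by an operator of norm $O(|a|/L)$. Taking $L$
large, we see that the resolvent on this circle is bounded on $r^aL^2$ for every
real $a$. So are the projection $P_\HH$ onto the kernel and the partial inverse
of $D$, being contour integrals of the resolvent.

Let $Q$ be $\sqrt2$ times the component of degree $-1$ of the partial inverse.
The identities $1-P_\HH=\dbar Q+Q\dbar$ and $P_\HH\dbar=0$ hold on compactly
supported forms. These are dense in each weighted graph norm, as $M$ is complete.
So the identities hold on $\CC$.
\end{proof}

Let $\mathcal A$ be the complex of sheaves on $X$ defined by imposing the same
growth condition locally on $X$. By Proposition~\ref{prop:compare} it consists of
modules over the smooth functions on $X$.

Near a point of $\Sigma$, take a symplectic frame of $TX(-\log\Sigma)$, the frames
$(\tau_j^{s_i}u_j)_j$ of the $V_{s_i}$, and a flat section of $L_d$. These induce a
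multivalued holomorphic frame of $\E$, whose members we denote by $e_\lambda$
according to their weights. It is orthonormal for a metric polynomially
equivalent to the given one. Now $\tau_1^{-d}$ is a single-valued section of
$L_d$. So by \eqref{eq:cartan} the sections
\begin{equation}\label{eq:generators}
e_\lambda\prod_mw_m^{\{b_m(\lambda)\}}
\end{equation}
are single-valued.

\begin{lemma}\label{lem:poincare}
The complex $\mathcal A$ is a resolution of a locally free sheaf $\Ebar$ on $X$,
for which \eqref{eq:generators} is a local frame.
\end{lemma}

\begin{proof}
Choose coordinates which include those $w_m$ vanishing at the point. By
Proposition~\ref{prop:compare} we may use a product metric on half-cylinders and
discs, and treat one section \eqref{eq:generators} at a time. Since
$0<\{b_m\}<1$, Laurent expansion shows that a holomorphic multiple of this section
satisfies the growth condition exactly when the coefficient extends over $\Sigma$.

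On the cylinder $\log w_m=y+i\vartheta$, after conjugation by the weight, $\dbar$
acts on the $n$th Fourier mode as $\frac12(\partial_y-n-\{b_m\})$. Since
$b_m\notin\Z$, these operators have inverses whose kernels decay exponentially,
uniformly in $n$. So $\dbar_m$ has an inverse $I_m$ which is bounded on $L^2$ with
any polynomial weight. In the disc variables use the Cauchy kernel.

The usual proof of the Dolbeault lemma, which removes one variable at a time, now
applies. It stays within $L^2$ coefficients because, for a cut-off $\chi(w_m)$,
$I_m(\chi\dbar_m\phi)=\chi\phi-I_m(\phi\,\dbar_m\chi)$.
\end{proof}

The frames \eqref{eq:generators} can be chosen algebraic, locally in the \'etale
topology. So $\Ebar$ is algebraic, and equivariant for the complexified rotations
about the axis.

\subsection{The kernel as a coherent cohomology group}

We have made no comparison of metrics as $q\to\infty$. The following argument
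shows that none is needed.

\begin{proposition}\label{prop:coherent}
If $\E$ is admissible then $R^i\pi_*\Ebar=0$ for $i\neq k-1$. The sheaf
$R^{k-1}\pi_*\Ebar$ is supported at $0$, and there is an equivariant graded
isomorphism $\HH(\E)\cong H^{k-1}(X,\Ebar)$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the complex of germs of sections of $\mathcal A$ along
$\pi^{-1}(0)$. By Lemma~\ref{lem:poincare}, $H^i(\mathcal G)$ is the stalk of
$R^i\pi_*\Ebar$ at $0$. This is a finitely generated module over the local ring
$\OO_0$. Cutting off in $q$ shows that there is an exact sequence
\[
0\to\mathcal K\to\CC\to\mathcal G\to0
\]
of complexes of $\C[q_2,\dots,q_k]$-modules, where $\mathcal K$ consists of the
forms vanishing near $\pi^{-1}(0)$. Let $\mm=(q_2,\dots,q_k)$. A power of $\mm$
annihilates $H^*(\CC)$, since this space is finite-dimensional and each $q_j$
raises the rotation weight.

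Multiplication by $\bar q_j/\sum_i|q_i|^2$ preserves $\mathcal K$, by
Lemma~\ref{lem:est}(i). So the Koszul complex of $q_2,\dots,q_k$ on each term of
$\mathcal K$ is exact, and the total complex is acyclic. Suppose $\mathcal K$ has
non-zero cohomology, and let $W$ be the highest non-zero group. Then $W/\mm W$ is
a cohomology group of the total complex, so $W=\mm W$. The image of $W$ in
$H^*(\CC)$ is therefore zero.

Thus $W$ is the quotient of some $H^i(\mathcal G)$ by the image of $H^i(\CC)$. That
image is killed by a power of $\mm$, so it is an $\OO_0$-submodule. Hence $W$ is
finitely generated over $\OO_0$, and Nakayama's lemma gives $W=0$, a contradiction.

So $\HH(\E)\cong H^*(\mathcal G)$, and the stalks at $0$ have finite length. The
supports of the $R^i\pi_*\Ebar$ are invariant under $\C^*$, which contracts
$\C^{k-1}$ to $0$. They are therefore contained in $\{0\}$, and
$H^*(\mathcal G)=H^*(X,\Ebar)$.

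Finally, $\pi$ is flat and proper with fibres of dimension $k-1$. So the stalks
are the cohomology of a complex of finite free $\OO_0$-modules in degrees
$0,\dots,k-1$. By the acyclicity lemma \cite{PS}, such a complex over a regular
local ring of dimension $k-1$, if its cohomology has finite length, is exact
except in the last degree.
\end{proof}

\subsection{The character}

It remains to compute $(-1)^{k-1}\chi(X,\Ebar)$. By the Lefschetz formula
\cite{Tho}, applied to the proper map $\pi$, the character $\chi(X,\Ebar)$ is a sum
over the fixed points. Each contributes the character of the fibre of $\Ebar$,
divided by $\prod(1-\nu^{-1})$, where $\nu$ runs over the tangent weights.

At a fixed point $q=z^k$ and the flag is spanned by monomials. The condition
$zF_i\subset F_{i+1}$ leaves one flag for each ordered partition $\kk$, namely
\[
u_{m_{a-1}+j}=\pm z^{k-m_a+j-1},\qquad1\leq j\leq k_a.
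\]
Exactly $w_{m_1},\dots,w_{m_{l-1}}$ vanish there. Choose the local frame $(u_i)$
equivariantly, and let $y_i$ be the weight of $u_i$. The normal direction to
$\{w_m=0\}$ has weight $xy_{m+1}/y_m$. For $m=m_a$ this is $x^{k_a+k_{a+1}}$.

Inside the product of $\C^{k-1}$ with the flag manifold, $X$ is cut out
transversally by the entries of $U^{-1}\beta_qU$ below the subdiagonal. Hence the
character of $TX(-\log\Sigma)$ is
\[
\sum_{j=2}^kx^j+(k-1)+(1-x)\sum_{i<j}y_j/y_i .
\]
Put $A_n(x)=\sum_{j=1}^{n-1}(n-j)x^j$. The last sum equals
$A_k(x)+\sum_a(A_{k_a}(x^{-1})-A_{k_a}(x))$, and
\[
(1-x)A_n(x)=(n-1)x-\sum_{j=2}^nx^j,\qquad
(1-x)A_n(x^{-1})=\sum_{j=2}^nx^{1-j}-(n-1).
\]
So the character is
\begin{equation}\label{eq:Tlog}
(l-1)(1+x)+\sum_a\sum_{j=2}^{k_a}(x^j+x^{1-j}).
\end{equation}
By \eqref{eq:equiv}, the rotation therefore acts on the extension of $E$ by
$e_\kk(t)$.

The weights of $TX$ are obtained from \eqref{eq:Tlog} by replacing the $l-1$
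trivial weights by the $x^{k_a+k_{a+1}}$. Including the factor $t^{k-1}$ from
\eqref{eq:equiv}, we find
\[
\frac{(-1)^{k-1}t^{k-1}}{\prod(1-\nu^{-1})}
=\frac{(-1)^{l-1}Z_\kk(t)}{\prod_{a<l}(1-t^{2(k_a+k_{a+1})})}.
\]

For $i=m_{a-1}+j$, the section $u_i$ has the weight of $z^{k-m_a+j-1}$. By
\eqref{eq:cartan}, $\tau_iu_i$ has the weight of $z^{i-1}$. These weights are $t$
to the powers
\[
2j-1-k_a+(k-m_{a-1}-m_a)\quad\text{and}\quad2j-1-k_a-(k-m_{a-1}-m_a).
\]
So the exponent of the weight of $\tau_i^su_i$ is the $i$th entry of
$\Theta_\kk(s)$. The function $w_{m_a}$ has weight $t^{2(k_a+k_{a+1})}$, while the
other $w_m$ and the flat section of $L_d$ are invariant. Reading off the weights
of the generators \eqref{eq:generators} gives \eqref{eq:index}.
Theorem~\ref{thm:index} is proved.

\section{Proof of Theorem~\ref{thm:dyons}}\label{sec:dyonproof}

We first explain the definition of $\F_n$. The real structure of $V_{1/2}$ comes
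from a flat bilinear pairing of $V_s$ with $V_{1-s}$, for which $\beta$ is
symmetric \cite{Hit83}. Letting $s\to0$ shows that $\beta^jv_0$ pairs trivially
with $v_1$ for $j<k-1$. So the pairing of $f_1$ and $f_2$ is a constant times the
coefficient of $z^{k-1}$ in $p^{-1}f_1f_2$ modulo $q$.

The lift of $\zeta=e^{2\pi i/k}$ which preserves the real structure is therefore,
up to sign, $(p,f)\mapsto(\zeta p,e^{\pi i/k}f)$. It has order $2k$. On sections of
$\Lambda^*(V_{1/2}\otimes\C^N)$ over $\Mt$, its eigenspace for $e^{\pi in/k}$ is
the space of sections of $\F_n$.

Now consider $\E=\bigotimes_{i=1}^N\Lambda^{\ell_i}V_{s_i}\otimes L_d$, with all
$s_i=\frac12$ for the moment. This is the summand of $\F_n$, for
$n=2d+\sum\ell_i$, on which the torus of $Spin_{2N}$ has weight
$\mathbf f=(\ell_i-k/2)_i$. Each $\lambda_i$ is a subset of $\{1,\dots,k\}$ of size
$\ell_i$. Suppose it meets the $a$th block of $\kk$ in $\ell_{ia}$ elements, and put
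$\mathbf f_a=(\ell_{ia}-k_a/2)_i$. Then $\sum_a\mathbf f_a=\mathbf f$, and
\[
\langle\lambda_i,\Theta_\kk(\tfrac12)\rangle\geq-\sum_a\ell_{ia}(k_a-\ell_{ia}).
\]
So the order at $t=0$ of the term $(\kk,\lambda)$ in \eqref{eq:index} is at least
\begin{equation}\label{eq:order}
\Big(1-\frac N4\Big)\sum_ak_a^2+\sum_a|\mathbf f_a|^2-1
+2\sum_{a<l}(k_a+k_{a+1})\{b_{m_a}(\lambda)\}.
\end{equation}
When $l=1$, exactly one $\lambda$ attains this bound, with leading coefficient $1$,
and all other powers of $t$ are higher by at least $2$. When $l\geq2$ we have
$\sum_{a<l}(k_a+k_{a+1})\geq k$.

A character of $SU_2$ is a Laurent polynomial invariant under $t\mapsto t^{-1}$. It
is therefore enough to find the terms of non-positive order.

(i) We have $2b_m\equiv-mn/k$ modulo $\Z$. As $n$ is prime to $k$, $\E$ is admissible
and $\{b_m\}\geq1/(2k)$. So the last term of \eqref{eq:order} is at least $1$ when
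$l\geq2$.

If $k$ is odd, the entries of $\mathbf f$ lie in $\Z+\frac12$. If $k$ is even they
are integers, and their sum is odd because $n$ is odd. In both cases
$|\mathbf f|^2\geq1$. Some $\mathbf f_a$ is then non-zero, so all terms with $l\geq2$
have positive order. The term $l=1$ begins with $t^{|\mathbf f|^2-1}$. Hence the
character is $1$ if $|\mathbf f|^2=1$, and $0$ otherwise.

For $k$ even the weights with $|\mathbf f|^2=1$ are the eight weights of the vector
representation. For $k$ odd they are the eight vectors
$(\pm\frac12,\pm\frac12,\pm\frac12,\pm\frac12)$ whose sum is congruent to $n$ modulo
$2$.

(ii) Again $\E$ is admissible. The terms with $l\geq2$ have positive order, now
because $1-N/4>0$. The term $l=1$ has order $(1-N/4)k^2+|\mathbf f|^2-1$. This is
positive except for $N=3$, $k=2$, $\mathbf f=0$, when it is zero. That weight does
occur in $\F_n$, since $n$ and $\sum\ell_i=3$ are both odd.

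(iii) Here $\mathbf f=0$. If $\lambda_i$ contains $j_i$ of the first $m$ indices, then
\[
b_m=\sum_is_i(j_i-m/2)-dm/k.
\]
If some $j_i\neq m/2$, this differs from a point of $\frac1{2k}\Z$ by a small
non-zero amount. Otherwise $m$ is even, and $b_m=-d(m/2)/(k/2)$ has fractional part
at least $2/k$. So $\E$ is admissible.

The term $l=1$ does not depend on the masses, and equals $t^{-1}+O(t)$. For $l\geq2$
the bound \eqref{eq:order} holds up to an error which tends to $0$ with the masses.
If the $\mathbf f_a$ do not all vanish, at least two of them are non-zero, and
\eqref{eq:order} is at least $1$. If they all vanish, it is at least $3$. The
character is therefore $t^{-1}+t$. This completes the proof of
Theorem~\ref{thm:dyons}.

\appendix
\section{Betti numbers of moduli of stable bundles}\label{sec:betti}

We prove Corollary~\ref{cor:betti}. For $\E=(\Lambda^*E)^{\otimes g}\otimes L_d$ we
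have $b_m=-dm/k$, so $\E$ is admissible when $d$ is prime to $k$. Also
\[
\tr\Lambda^*(e_\kk(t))=t^{1-\sum k_a^2}(1+t)^{2(l-1)}
\prod_a\prod_{j=2}^{k_a}(1+t^{2j-1})^2.
\]
Put
\[
P_n(t)=\frac{(1+t)^{2g}}{1-t^2}\prod_{j=2}^n
\frac{(1+t^{2j-1})^{2g}}{(1-t^{2j})(1-t^{2j-2})}.
\]
After multiplication by $t^{(g-1)(k^2-1)}$, formula \eqref{eq:index} becomes
\[
\frac1{P_1}\sum_\kk(-1)^{l-1}t^{2(g-1)\sum_{a<a'}k_ak_{a'}}
P_{k_1}\cdots P_{k_l}\prod_{a=1}^{l-1}
\frac{t^{2(k_a+k_{a+1})\{-dm_a/k\}}}{1-t^{2(k_a+k_{a+1})}}.
\]
For $g\geq2$ this is Zagier's closed formula \cite{Zag} (see also \cite{LR}) for the
Poincar\'e polynomial of $\mathcal N$, obtained by solving the recursion of Harder,
Narasimhan, Atiyah and Bott. Since $\dim_\C\mathcal N=(g-1)(k^2-1)$, the two
representations in the corollary have the same character.

For $g=1$ the term $l=1$ is $1+O(t)$ and all the others vanish at $t=0$. By symmetry
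under $t\mapsto t^{-1}$ the character is $1$.

\end{document}
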